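\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\G{\Gamma}
\def\L{\Lambda}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\R{\mathcal{R}}
\def\AF{\mathcal{AF}}
\def\Aut{{\rm Aut}}
\def\Out{{\rm Out}}
\def\Per{{\rm Per}}
\def\vcd{{\rm vcd}}
\def\rank{{\rm rank}}
\def\tr{{\rm tr}}
\def\<{\langle}
\def\>{\rangle}
\def\e{\varepsilon}
\def\w{\omega}
\def\f{\varphi}

\title{Measure equivalence rigidity of $\Aut(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for $n\ge 3$, a countable group that is measure equivalent to $\Aut(F_n)$ is virtually isomorphic to it. More precisely, every self-coupling of $\Aut(F_n)$ factors through the action of the group on itself by left and right multiplication. The proof reconstructs the incidence geometry of free factors from the coupling.
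\end{abstract}

\maketitle

\section{Introduction}

This article determines the groups that are measure equivalent to the automorphism group of a free group $F_n$. We shall prove that there are none besides the obvious ones. The theorem is a measurable descendant of the non-abelian Fundamental Theorem of Projective Geometry due to Bestvina and Bridson \cite{BB}, and we begin by describing the connection.

A {\em coupling} of countable groups $\G$ and $\L$ is a non-zero, $\sigma$-finite, standard measure space with commuting measure-preserving actions of $\G$ on the left and $\L$ on the right, each of which is free and has a fundamental domain of finite measure. Following Gromov, groups that admit a coupling are called {\em measure equivalent}. An isomorphism between subgroups of finite index gives rise to a coupling, and so does a locally compact group that contains $\G$ and $\L$ as lattices.

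Bestvina and Bridson proved that every automorphism of the complex $\AF_n$ of free factors of $F_n$ is induced by an element of $\Aut(F_n)$. Thus, to show that a transformation comes from $\Aut(F_n)$, it is enough to recognise the free factors, and the inclusions between them, by properties that the transformation has to preserve. We apply this idea to couplings. At almost every point, a self-coupling of $\Aut(F_n)$ turns out to determine an incidence-preserving permutation of the free factors of rank $1$ and $2$.

\begin{theorem}\label{thm1}
Let $n\ge3$ and let $\Sigma$ be a coupling of $\Aut(F_n)$ with itself. There is an essentially unique measurable map $\Theta:\Sigma\to\Aut(F_n)$ such that $\Theta(g\w\gamma)=g\,\Theta(\w)\gamma$ for all $g,\gamma\in\Aut(F_n)$ and almost every $\w$.
\end{theorem}

In the language of \cite{BFS}, the group $\Aut(F_n)$ is {\em taut}. By an argument of Furman \cite{Fu1}, this settles its measure equivalence class.

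\begin{theorem}\label{thm2}
Let $n\ge3$. A countable group $\L$ is measure equivalent to $\Aut(F_n)$ if and only if there is a homomorphism $\L\to\Aut(F_n)$ with finite kernel and image of finite index.
\end{theorem}

In Section \ref{s:end} we deduce that every free ergodic probability measure preserving action of $\Aut(F_n)$ is superrigid for orbit equivalence, and we describe the locally compact groups that contain $\Aut(F_n)$ as a lattice.

These results belong to the analogy between lattices, mapping class groups and automorphism groups of free groups. Furman \cite{Fu1} classified the groups measure equivalent to a lattice in a simple Lie group of higher rank. Kida \cite{Ki1} proved the analogues of our theorems for mapping class groups, by reducing them to Ivanov's theorem on automorphisms of the curve complex, and Chifan and Kida \cite{CK} treated surface braid groups. Guirardel and Horbez \cite{GH} proved the analogues for $\Out(F_n)$. To the best of our knowledge, the case of $\Aut(F_n)$ was open for every $n\ge3$. It does not follow formally from \cite{GH}, because a coupling has no evident reason to respect the inner automorphisms, and we make no use of that paper.

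The closest earlier result on $\Aut(F_n)$ is the theorem of Bridson and Wade \cite{BW} that it equals its own abstract commensurator. This is the case of Theorem \ref{thm1} in which $\Sigma$ is countable. We take two things from their work. One is a refinement of the Bestvina--Bridson theorem to factors of rank at most $2$. The other is the plan of locating rank $2$ factors inside direct products of $2n-3$ free groups. Their analysis of these products concerns subgroups, whereas a coupling provides only cocycles, and most of our work goes into replacing it.

The first stage of the proof (Section \ref{s:products}) uses $\ell^2$-Betti numbers to limit the direct products that embed measurably in $\Out(F_n)$ and in various subgroups of $\Aut(F_n)$. Among the non-abelian subgroups of $F_n$, these limits single out the ones that lie in a free factor of rank $2$.

The second stage (Section \ref{s:gap}) produces such subgroups. Its main result, the {\em Gap Lemma}, concerns a pair of commuting subgroups: either the first has spectral gap modulo inner automorphisms, or the second, viewed through the coupling, fixes a non-abelian subgroup of $F_n$. The geometric input is an elementary growth estimate in the Cayley tree.

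In the third stage (Section \ref{s:recognise}) we apply these tools to a product of $2n-3$ free groups. One of the factors is a rank $2$ free factor acting by inner automorphisms, but nothing inside the product distinguishes it from the others. We break the symmetry by proving that a coupling cannot carry a Nielsen automorphism into the inner automorphisms. It follows that rank $2$ free factors are carried to rank $2$ free factors, and the rigidity of $\AF_n$ then completes the proof (Section \ref{s:end}).

\section{Background and Preliminaries}

Throughout, $n\ge3$ and we write
$$F=F_n,\qquad \G=\Aut(F),\qquad Q=\Out(F).$$
We identify $w\in F$ with the inner automorphism $g\mapsto wgw^{-1}$, so $Q=\G/F$. Word length in $F$ is denoted by $|w|$, and the $j$-th $\ell^2$-Betti number of a group $H$ by $\beta_j(H)$. We abbreviate ``probability measure preserving'' to p.m.p., and we ignore null sets.

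\subsection{Free factors}

For $S\subset F$, let $\G_S<\G$ be the pointwise stabiliser and $N(S)<\G$ the setwise stabiliser. An intersection of free factors is a free factor, so each subgroup of $F$ lies in a smallest free factor, its {\em hull}. A non-trivial free factor $C$ is malnormal, so it is closed under taking roots and $N(C)\cap F=C$.

Ascending chains of fixed subgroups of sets of automorphisms of $F$ have bounded length \cite{MV}. Hence every $S\subset F$ has a finite subset with the same pointwise stabiliser. We also recall that $\vcd(\Out(F_r))=2r-3$ for $r\ge2$, see \cite{CV}.

We shall use the theorem of Bestvina and Bridson \cite{BB} in the following form.

\begin{theorem}[{\cite[Theorem C]{BW}}]\label{t:incidence}
Every automorphism of the subgraph of $\AF_n$ spanned by the free factors of rank $1$ and $2$ is induced by a unique element of $\G$.
\end{theorem}

\subsection{Containment through a coupling}

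A {\em measure embedding} of $H$ in $\L$ is defined in the same way as a coupling, except that the fundamental domain for $H$ is allowed to have infinite measure. The {\em finite part} of a measure-preserving action of a countable group on a space $\Omega$ is the essential union of the invariant sets of finite measure. It is null if and only if $L^2(\Omega)$ has no non-zero invariant vector.

From now on $\Sigma$ is a fixed coupling of $\G$ with itself. We choose a fundamental domain $X$ for the right action, scale the measure so that $X$ has measure $1$, and identify $X$ with $\Sigma/\G$. The equation $gx=(g\cdot x)\,c(g,x)$ defines a p.m.p.\ action of $\G$ on $X$ and a cocycle $c:\G\times X\to\G$. For $\L<\G$ we have $\Sigma/\L=X\times\G/\L$, with action $g(x,\gamma\L)=(g\cdot x,\,c(g,x)\gamma\L)$. In particular $\Sigma/F=X\times Q$. The finite part of a subgroup acting on $\Sigma/\L$ is the union of the invariant sets that have finite fibres over $X$.

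\begin{definition}
For $H,\L<\G$ and $\w\in\Sigma$, we write $H\preceq_\w\L$ if the image of $\w$ lies in the finite part of the action of $H$ on $\Sigma/\L$. We write $\L\preceq^\w H$ for the same relation with the two sides of the coupling exchanged. For an element $g$, we abbreviate $\<g\>\preceq_\w\L$ to $g\preceq_\w\L$.
\end{definition}

This is an elementary version of Popa's intertwining relation \cite{Po}. When $\Sigma=\G$, it says that $\w^{-1}H\w$ is virtually contained in $\L$. If $H\preceq_\w\L$ on a set of positive measure, then some subset of $\Sigma$ is a measure embedding of $H$ in $\L$. In particular, if $H$ is infinite then so is $\L$.

\begin{lemma}\label{l:calculus}
The following hold for almost every $\w$.
\begin{enumerate}
\item $H\preceq_\w\L$ if and only if $gHg^{-1}\preceq_{g\w\gamma}\gamma^{-1}\L\gamma$. The relation persists if one shrinks $H$, enlarges $\L$, or replaces $\L$ by a subgroup of finite index.
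\item If $H\preceq_\w\L$ and $H\preceq_\w\L'$, then $H\preceq_\w\L\cap\L'$.
\item If $H'$ normalises $H$, and $H\preceq_\w\L$ and $H'\preceq_\w\L$, then $HH'\preceq_\w\L$.
\item Let $y$ be a measurable map from an $(H\times\G)$-invariant subset of $\Sigma$ to a countable $\G$-set, with $y(h\w\gamma)=\gamma^{-1}y(\w)$ for $h\in H$ and $\gamma\in\G$. Then $H\preceq_\w{\rm Stab}(y(\w))$ wherever $y$ is defined.
\item If $H\preceq_\w\L$ and $\L\preceq^\w H'$, then $H\cap H'$ has finite index in $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (1) is immediate. For (2), take the fibre product over $X$ of two invariant sets with finite fibres.

For (3), let $U,U'\subset\Sigma/\L$ have finite measure and be invariant under $H$ and $H'$ respectively. The projection of $1_U$ to the $H'$-invariant vectors is positive on $U\cap U'$. It is also $H$-invariant, since it lies in the closed convex hull of the $H'$-translates of $1_U$. Its superlevel sets show that $U\cap U'$ lies in the finite part for $HH'$.

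For (4), note that $y^{-1}(y_0)/{\rm Stab}(y_0)$ is $H$-invariant and injects into $X$.

For (5), let $\Sigma_0$ and $\Sigma_1$ be invariant under $H\times\L$ and $H'\times\L$ respectively. Suppose that $\Sigma_0/\L$ and $H'\backslash\Sigma_1$ have finite measure and that $\Sigma_0\cap\Sigma_1$ is not null. The number of cosets $gH'$ with $\w\in g\Sigma_1$ is a $(\G\times\L)$-invariant function of $\w$. Its integral over $\G\backslash\Sigma$ is the measure of $H'\backslash\Sigma_1$, so after shrinking $\Sigma_0$ we may assume that it is bounded there. The sets $(h\Sigma_1\cap\Sigma_0)/\L$, for $h\in H/(H\cap H')$, then have equal positive measure and bounded overlap in $\Sigma_0/\L$. So there are finitely many of them.
\end{proof}

\subsection{Periodic elements}\label{s:per}

For $H<\G$ we define
$$\Per_\w(H)=\{w\in F\mid H\preceq_\w\G_w\}.$$
Thus, for $x\in X$, we have $w\in\Per_x(H)$ when $(x,w)$ lies in the finite part of the action of $H$ on $X\times F$.

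By Lemma \ref{l:calculus}(2), $B=\Per_\w(H)$ is a subgroup of $F$. Since $\G_B=\G_S$ for some finite $S\subset B$, we have $H\preceq_\w\G_B$, and $B$ is the fixed subgroup of $\G_S$. In particular $B$ takes only countably many values. If $H'$ normalises $H$, then $\Per_{h\w\gamma}(H)=\gamma^{-1}(\Per_\w(H))$ for $h\in H'$. Lemma \ref{l:calculus}(4) therefore gives
\begin{equation}\label{e:per}
H\preceq_\w\G_B\quad\text{and}\quad H'\preceq_\w N(B),\qquad\text{where }B=\Per_\w(H).
\end{equation}

Whenever a subgroup depends on $\w$ and takes countably many values, we shall argue on a set where it is constant. The conditions ``$\Per_\w(H)$ is abelian'' and ``$H\preceq_\w F$'' are invariant under the right action. They define subsets of $X$ that are invariant under the normaliser of $H$.

\subsection{Amenable relations}\label{s:amenable}

A measure-preserving equivalence relation $\R$ with countable classes is {\em amenable} if there are probability measures $f_l(z)$ on the class of $z$, depending measurably on $z$, such that $\|f_l(z)-f_l(z')\|_1\to0$ for almost all $(z,z')\in\R$. Amenability passes to subrelations and to increasing unions, and it can be checked by restricting to each of countably many sets that cover the space. The orbit relation of a free p.m.p.\ action of $F_2$ is not amenable. For these facts see \cite{CFW,KM}.

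We need two well-known criteria.

\smallskip
(a) {\em If the classes of $\R$ are the components of a measurable graph of polynomial growth, then $\R$ is amenable.} Take $f_l(z)$ proportional to $e^{-d(z,\cdot)/l}$.

\smallskip
(b) {\em Let $u:\R\to F$ be a cocycle with $u(z',z)\ne1$ for $z'\ne z$. If there is a measurable map $\xi$ to $\partial F$ with $\xi(z')=u(z',z)\xi(z)$, then $\R$ is amenable} (cf.\ \cite{Ad}). Embed the class of $z$ in $F$ by $z'\mapsto u(z',z)^{-1}$. To define $f_l(z)$, give mass $1/l$ to each of the first $l$ vertices of the ray from $1$ to $\xi(z)$, and share the mass of each vertex equally among the nearest points of the class.

\smallskip
A unitary representation $\pi$ of $H$ has {\em spectral gap} if it does not have almost invariant vectors. Equivalently, $\|\pi(\mu)\|<1$ for some symmetric probability measure $\mu$ on $H$.

\section{Bounding the size of direct products}\label{s:products}

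The arguments in the first part of this section are variations on Gaboriau's work on $\ell^2$-Betti numbers and ergodic dimension \cite{Ga}. We use the algebraic framework of L\"uck, Sauer and Thom \cite{Lu,Sa,Th}.

\subsection{A dimension that controls measure embeddings}

Let $M$ be a von Neumann algebra with a faithful normal tracial state, and let $W$ be a left $M$-module. The {\em size} of $w\in W$ is
$$[w]=\inf\{\tr(1-q)\mid q\in M\text{ is a projection and }qw=0\}.$$
Size is subadditive, and it is not increased by $M$-linear maps or by multiplication by elements of $M$. We call $W$ {\em null} if $\dim_MW=0$. This is equivalent to all elements having size $0$ \cite[Theorem 2.4]{Sa}. Null modules are closed under submodules, quotients, extensions and direct sums. A map with null kernel preserves size, and if a map has null cokernel then every element of its target is within arbitrarily small size of the image.

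Trace-preserving inclusions are flat and preserve dimension \cite[Theorems 2.6 and 4.3]{Sa}. So if $M$ contains the group von Neumann algebra $LH$, then
\begin{equation}\label{e:betti}
H_j(H;M)=M\otimes_{LH}H_j(H;LH)\quad\text{has dimension }\beta_j(H).
\end{equation}

\begin{definition}
Let $G$ have a p.m.p.\ action on $Y$. An {\em admissible module} over $(G,Y)$ is a module $W$ over some $M$ as above, with an $M$-linear action of the algebraic crossed product $L^\infty(Y)\rtimes G$, such that for each $w\in W$ we have $[1_Uw]\to0$ as the measure of $U\subset Y$ tends to $0$.

We define $\delta(G)$ to be the least $d\ge0$ for which there is a $Y$ such that $H_j(G;W)$ is null for all admissible $W$ and all $j>d$.
\end{definition}

\begin{lemma}\label{l:delta}
Let $G$ be a countable group and $J$ a normal subgroup.
\begin{enumerate}
\item $\delta(G)\le\delta(J)+\vcd(G/J)$. In particular $\delta(G)\le\vcd(G)$.
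\item If $G/J$ is virtually polycyclic, then $\delta(G)\le\delta(J)$.
\item If $G$ acts without inversions on a countable contractible simplicial complex of dimension $d$, with virtually polycyclic stabilisers, then $\delta(G)\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every p.m.p.\ action of a subgroup is a factor of the restriction of a p.m.p.\ action of $G$, namely the co-induced action. Taking products, we may choose a single $Y$ that serves for countably many subgroups at once. Then (1) follows from the Hochschild--Serre spectral sequence.

By (1) and induction, it suffices to prove (2) when $G/J=\<t\>$ is infinite cyclic. There are exact sequences
$$0\to H_j(J;W)_t\to H_j(G;W)\to H_{j-1}(J;W)^t\to0,$$
and we claim that the last term is always null, for a suitable $Y$. Multiply $Y$ by the $2$-adic integers, on which $J$ acts trivially and $t$ adds $1$. The indicator function $e_l$ of the multiples of $2^l$ acts on $H_*(J;W)$, and $\sum_{0\le s<2^l}t^se_lt^{-s}=1$. A $t$-invariant class $z$ therefore equals $(\sum_st^s)e_lz$, whence $[z]\le[e_lz]$. As $z$ is represented by a chain with finitely many coefficients, admissibility gives $[e_lz]\to0$.

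Finally, (2) shows that the stabilisers in (3) have $\delta=0$, so (3) follows from the equivariant homology spectral sequence.
\end{proof}

\begin{proposition}\label{p:embed}
Let $H$ and $\L$ be countable groups.
\begin{enumerate}
\item If $H$ measure embeds in $\L$, then $\beta_j(H)=0$ for $j>\delta(\L)$.
\item If $H\times\Z$ measure embeds in $\L$ and $\vcd(\L)\le d$, then $\beta_d(H)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Omega$ be the measure embedding, scaled so that $\Omega/\L$ has measure $1$. Let $Y$ realise $\delta(\L)$. Replacing $\Omega$ by $\Omega\times Y$, we may assume that there is an $H$-invariant, $\L$-equivariant map $\Omega\to Y$ that pulls back null sets to null sets.

Let $M$ be the von Neumann crossed product $L^\infty(\Omega/\L)\rtimes H$, with canonical unitaries $u_h$. Let $V$ be the space of bounded measurable functions on $\Omega$ whose support meets the $\L$-orbits in sets of bounded cardinality. Define
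$$W=M\otimes_{L^\infty(\Omega/\L)}V.$$
Both $\L$ and $L^\infty(\Omega)$ act on $W$ through $V$, and $H$ acts by $h(m\otimes v)=mu_h^{-1}\otimes hv$. These actions are $M$-linear.

If $E$ is the image in $\Omega/\L$ of the support of $v$, then $m\otimes v=m1_E\otimes v$. Therefore
\begin{equation}\label{e:size}
[m\otimes v]\le\text{the measure of the support of }v.
\end{equation}
It follows that, for any countable partition $\Omega=\bigsqcup\Omega_i$, the submodule $\bigoplus_i1_{\Omega_i}W$ has null quotient in $W$. We apply this to the translates of a fundamental domain for $\L$, and then for $H$. In each case the submodule is an induced module, so $H_q(\L;W)$ and $H_q(H;W)$ are null for $q>0$. Moreover, summation over $\L$-orbits gives an $H$-equivariant map $W_\L\to M$ with null kernel and cokernel. The two spectral sequences for $H\times\L$ now show that the natural maps
\begin{equation}\label{e:zigzag}
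H_j(H;M)\longleftarrow H_j(H\times\L;W)\longrightarrow H_j(\L;W_H)
\end{equation}
have null kernel and cokernel. By \eqref{e:size}, the module of coinvariants $W_H$ is admissible over $(\L,Y)$. Together with \eqref{e:betti}, this proves (1).

For (2), let $t$ generate the factor $\Z$. It acts on $M$, fixing $LH$, and hence acts semilinearly on \eqref{e:zigzag}, preserving sizes. If $\beta_d(H)>0$, then by \eqref{e:betti} there is a $t$-invariant class $z\in H_d(H;M)$ with $[z]>0$. Since $\C$ has a projective resolution of length $d$ over $\C\L$, the module $H_d(\L;W_H)$ embeds $t$-equivariantly in a direct sum of copies of $W_H$. Given $\e>0$, we move $z$ by less than $\e$ and transport it across \eqref{e:zigzag}. This yields an element $w$ of the direct sum with
$$[w]\ge[z]-\e\quad\text{and}\quad[w-t^jw]\le2\e\ \text{ for all }j.$$

The algebra $L^\infty(H\backslash\Omega)$ acts on the direct sum, and $w=1_Ew$ for some $E\subset H\backslash\Omega$ of finite measure. Hence
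$$w=1_{t^jE}\,w+(1-1_{t^jE})(w-t^jw).$$
As $\<t\>$ has a fundamental domain in $H\backslash\Omega$, the measure of $E\cap t^jE$ tends to $0$. So $[1_{t^jE}\,w]\to0$ by \eqref{e:size}. Thus $[z]\le3\e$ for every $\e>0$, a contradiction.
\end{proof}

\subsection{From spectral gap to measure embeddings}

We shall need to apply Proposition \ref{p:embed}(2) to actions that have no fundamental domain. We do this by running a tree-indexed random walk \cite{BP} in each factor, in the spirit of \cite{GLy}.

\begin{corollary}\label{c:walk}
Let $H_0,H_1,\dots,H_d$ and $\L$ be countable groups with pairwise commuting measure-preserving actions on $\Omega$. Suppose that $\L$ acts freely, with a fundamental domain $\Omega_0$ of finite positive measure. If $H_0$ has no non-zero invariant vector in $L^2(\Omega)$ and each of $H_1,\dots,H_d$ has spectral gap there, then $\vcd(\L)>d$.
\end{corollary}

\begin{proof}
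Let $\pi$ be the representation on $L^2(\Omega)$ and put $\zeta=1_{\Omega_0}$. For $i\ge1$, taking a convolution power gives a symmetric probability measure $\mu_i$ on $H_i$ with $0\le\pi(\mu_i)\le1/4$.

For $H_0$, start from a symmetric generating measure $\nu$ with $\pi(\nu)\ge0$. The spectral measure of $\pi(\nu)$ at $\zeta$ has no atom at $1$. Choose $t_s\uparrow1$ so that it gives mass at most $4^{-s}$ to $(t_s,1]$, and choose $l_s$ with $t_s^{l_s}\le1/2$. Put $\mu_0=\sum_{s\ge1}2^{-s}\nu^{*l_s}$. Since $1-\sum_r2^{-r}t^{l_r}\ge2^{-s-1}$ for $t\in[0,t_s]$, the spectral integral $\<(1-\pi(\mu_0))^{-1}\zeta,\zeta\>$ is finite.

Let $E_0=\Z$ and $E_i=F_2$ for $i\ge1$. Label the positively oriented edges of the Cayley tree of $E_i$ independently with law $\mu_i$, and let $Y_i$ be the probability space of labellings. Multiplying labels along geodesics gives a cocycle $\sigma_i:E_i\times Y_i\to H_i$ for which $\sigma_i(e,\cdot)$ has law $\mu_i^{*|e|}$. Through these cocycles, $E=\prod E_i$ acts on $\Omega\times\prod Y_i$, commuting with $\L$. Write $U=\Omega_0\times\prod Y_i$. The sum over $e\in E$ of the measure of $eU\cap U$ is
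$$\Big\<\prod_{i=0}^d\Big(\sum_{e\in E_i}\pi(\mu_i)^{|e|}\Big)\zeta,\ \zeta\Big\>.$$
The operators here are positive and commute. The factors with $i\ge1$ are bounded, and the factor with $i=0$ is at most $2(1-\pi(\mu_0))^{-1}$. So the sum is finite.

Thus, for almost every point, only finitely many $e\in E$ carry it into any given $\L$-translate of $U$. As $E$ is torsion-free, it acts freely with a fundamental domain. We have obtained a measure embedding of $F_2^d\times\Z$ in $\L$. Since $\beta_d(F_2^d)=1$, Proposition \ref{p:embed}(2) completes the proof.
\end{proof}

\subsection{Stabilisers of subgroups of $F$}

\begin{lemma}\label{l:factor}
Let $C<F$ be a free factor of rank $r$.
\begin{enumerate}
\item If $r\ge2$, then $\vcd(\G_C)\le2(n-r)$.
\item If $r=1$, then $\delta(N(C))\le2n-4$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $s=n-r>0$. The group $N(C)$ acts on the spine of Outer space relative to $C$, which is contractible \cite{GL1,GL2}. The spine is the geometric realisation of the poset, ordered by collapse, of marked graphs of groups with trivial edge groups of the following kind: the underlying graph has rank $s$, one {\em special} vertex carries $C$, and the other vertices carry the trivial group and have valence at least $3$.

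If the special vertex has valence $1$, we collapse its edge. This is a monotone, order-preserving retraction, so the subcomplex $K$ on which the special vertex has valence at least $2$ is also contractible.

Consider a simplex of $K$. Suppose that in its largest graph the special vertex has valence $v$ and there are $t$ other vertices. The simplex has dimension at most $t$. The sum over all vertices of the valence minus $2$ is $2s-2$, so $t+v\le2s$. The outer automorphisms that stabilise this graph of groups and act on $C$ by inner automorphisms form a finite extension of the group of twists, which is $C^v$ modulo the diagonal copy of the centre of $C$, see \cite{Le,GL1}.

If $r\ge2$, then $\G_C$ embeds in $Q$ and the stabiliser of the simplex in $\G_C$ has $\vcd$ at most $v$. So $\vcd(\G_C)\le\max(t+v)\le2s$. If $r=1$, then the kernel of $N(C)\to Q$ is $C$, and the stabilisers in $N(C)$ are virtually polycyclic. As $\dim K\le2s-2=2n-4$, Lemma \ref{l:delta}(3) applies.
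\end{proof}

\begin{lemma}\label{l:jsj}
Let $B<F$ be a non-abelian subgroup whose hull $C$ has rank $r$.
\begin{enumerate}
\item If $r=2$, then $\G_B/\G_C$ is finitely generated and virtually abelian.
\item If $r\ge3$, then $\delta(\G_B)\le2n-5$.
\end{enumerate}
Consequently, if $F_2^{2n-4}$ measure embeds in $\G_B$, then $r=2$.
\end{lemma}

\begin{proof}
We may replace $B$ by a finitely generated non-abelian subgroup with the same hull and the same pointwise stabiliser. The group $\G_B$ preserves $C$, and $O=\G_B/\G_C$ embeds in $\Out(C)$ because $B$ has trivial centraliser.

Since $C$ is freely indecomposable relative to $B$, it has a canonical JSJ splitting relative to $B$, with infinite cyclic edge groups. We use the description of Guirardel and Levitt \cite[\S\S2.2--2.4]{GL3}. Each vertex group $C_v$ is cyclic, rigid, or a non-abelian surface group that meets the conjugates of $B$ only in boundary subgroups. A normal subgroup of finite index in $O$ maps to $\prod_v\Out(C_v)$ with finitely generated abelian kernel, and its image in $\Out(C_v)$ is finite unless $v$ is a surface vertex.

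Additivity of Euler characteristic gives $\sum_v(\rank(C_v)-1)=r-1$. The vertex group containing $B$ is non-abelian and is not of surface type, so the surface vertices contribute at most $r-2$ to this sum. If $r=2$ there are none, which proves (1). If $r\ge3$, the product of the groups $\Out(C_v)$ over the surface vertices has $\vcd$ at most $\sum(2\,\rank(C_v)-3)\le2r-5$. Lemmas \ref{l:delta} and \ref{l:factor} then give $\delta(\G_B)\le2(n-r)+2r-5$.

The last assertion follows from Proposition \ref{p:embed}(1).
\end{proof}

\section{Commuting subgroups and the Gap Lemma}\label{s:gap}

\subsection{Growth in an outer class}

We study the action $\f\mapsto u\f v^{-1}$ of $F\times F$ on $\G$. Choose a representative $\f_0$ of each outer class, and write each $\f$ in that class as $\f=p(\f)^{-1}\f_0$ with $p(\f)\in F$. Then
\begin{equation}\label{e:move}
p(u\f v^{-1})=\f_0(v)\,p(\f)\,u^{-1}.
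\end{equation}
We regard $F$ as the vertex set of its Cayley tree. Let $K_r$ be the convex hull of $\{\f_0(w)\mid|w|\le r\}$. The {\em depth} $r(\f)$ is the least integer $r\ge0$ such that $d(p(\f),K_r)\le r$. Note that $r(\f)\le|p(\f)|$.

Automorphisms of large depth point towards $\partial F$, while those of bounded depth form a set of polynomial growth. The reason for the latter is familiar from the study of systems of isometries in Rips theory \cite{GLP}.

\begin{lemma}\label{l:growth}
\begin{enumerate}
\item If $r(\f)>|v|$, then the words $p(\f)^{-1}$ and $p(\f v^{-1})^{-1}$ have a common prefix of length $r(\f)$.
\item Given $r$ and $L$, there is a polynomial $q$ with the following property. Starting from any automorphism of depth at most $r$, at most $q(R)$ automorphisms can be reached by $R$ or fewer moves $\psi\mapsto u\psi v^{-1}$ with $|u|,|v|\le L$, if the depth remains at most $r$ after each move.
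\end{enumerate}
\end{lemma}

\begin{proof}
The words in (1) label the geodesics from $p(\f)$ to $1$ and to $\f_0(v^{-1})$. Both endpoints lie in the subtree $K_{r(\f)-1}$, which is at distance at least $r(\f)$ from $p(\f)$.

For (2), all of the automorphisms concerned have the same $\f_0$. If $\psi$ has depth at most $r$, then $p=p(\psi)$ is within $r$ of a vertex $y$ on one of the segments $[1,\f_0(w)]$ with $|w|\le r$. As $y$ varies along this segment, $|\f_0(v)y|=d(\f_0(v)^{-1},y)$ is given by one of two formulae $\pm|y|+a$, with $a$ depending only on $v$, $w$ and the sign. The numbers $|p|$ and $|\f_0(v)pu^{-1}|$ differ from $|y|$ and $|\f_0(v)y|$ by at most $r+L$.

By \eqref{e:move}, each move therefore changes $|p|$ by a map $t\mapsto\pm t+a$, where $a$ belongs to a set of integers whose cardinality $D$ is bounded in terms of $n$, $r$ and $L$. After at most $R$ moves, $|p|$ takes at most $2(2R+1)^D$ values. Finally, the number of vertices of a given length within $r$ of $K_r$ is bounded in terms of $n$ and $r$.
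\end{proof}

\subsection{The Gap Lemma}

The proof of the next theorem follows a pattern that goes back to Adams \cite{Ad} and Ozawa \cite{Oz}: we let elements of one group tend to infinity, and obtain amenability for a group that commutes with it.

\begin{theorem}[The Gap Lemma]\label{t:gap}
Let $H,H'<\G$ be commuting subgroups. Let $X_0\subset X$ be a set of positive measure, invariant under both, on which $\Per_x(H')$ is abelian.
\begin{enumerate}
\item If $H$ is not amenable, then it has spectral gap on $L^2(X_0\times Q)$.
\item If $s,t\in H$ freely generate a free group, then the set of $x\in X_0$ with $s\preceq_xF$ and $t\preceq_xF$ is null.
\end{enumerate}
\end{theorem}

\begin{proof}
We construct a free p.m.p.\ action of $H$ on a space $Z$, show that a certain subrelation of its orbit relation is amenable, and deduce both statements from this.

\smallskip
{\it Step 1: The space $Z$.}
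Let $\nu$ be a symmetric probability measure with full support on $H'$. Choose $x\in X_0$ uniformly and, independently, $h\in H'$ with law $\nu^{*m}$. Put $y=h\cdot x$ and $\f_g=c(h,g\cdot x)$ for $g\in H$. As $g$ and $h$ commute,
\begin{equation}\label{e:commute}
\f_g=c(g,y)\,\f_1\,c(g,x)^{-1}.
\end{equation}

By hypothesis, the action of $H'$ on the set of triples $(x,w_1,w_2)\in X_0\times F\times F$ with $w_1w_2\ne w_2w_1$ has null finite part. So the powers of the averaging operator of $\nu$ tend strongly to $0$ on the $L^2$-space of this set. Hence, for each fixed $\ell$, the following holds with probability tending to $1$ as $m\to\infty$:
\begin{equation}\label{e:cyclic}
\text{the elements $w\in F$ with $|w|\le\ell$ and $|\f_1(w)|\le\ell$ all commute.}
\end{equation}

Let $\mathcal K$ be the compact space $(\mathbb N\cup\{\infty\})\times(F\cup\partial F)$, and define $\kappa:\G\to\mathcal K$ by $\kappa(\f)=(r(\f),p(\f)^{-1})$. Let $\lambda_m$ be the law of $(x,y,(\kappa(\f_g))_{g\in H})$ on $X_0\times X_0\times\mathcal K^H$. It is invariant under the action of $H$ that is diagonal on $X_0\times X_0$ and shifts $\mathcal K^H$.

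The marginals of $\lambda_m$ on each copy of $X_0$ do not depend on $m$. So, along a subsequence, the integrals of all functions $f_1\otimes f_2\otimes f_3$, with $f_1,f_2$ bounded and measurable and $f_3$ continuous, converge to their integrals against a probability measure $\lambda$. (Take a weak limit for a compact metric model of $X_0$, and approximate $f_1,f_2$ in $L^1$ by continuous functions.) The measure $\lambda$ is $H$-invariant, and
\begin{equation}\label{e:limit}
\lambda(U_1\times U_2\times O)\le\liminf\lambda_m(U_1\times U_2\times O)
\end{equation}
for measurable $U_1,U_2$ and open $O$. By the mean ergodic theorem, under $\lambda$ the points $x$ and $y$ lie in the same ergodic component of $H'$ and are conditionally independent given that component.

Let $Z$ be the product of this probability space with a free p.m.p.\ action of $H$. We denote the coordinates of $z\in Z$ by $x$, $y$ and $(r_g,\xi_g)_{g\in H}$, and we define
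$$\R=\{(z,gz)\mid g\in H,\ c(g,x)\in F,\ c(g,y)\in F\}.$$

\smallskip
{\it Step 2: $\R$ is amenable.}
Partition $X_0$ into countably many sets $U$, each contained in a fundamental domain for the left action on $\Sigma$. Then $g\mapsto c(g,x)$ is injective on $\{g\mid g\cdot x\in U\}$. It suffices to treat the restrictions of $\R$ to the sets
$$\{y\in U,\ r_1=\infty\}\qquad\text{and}\qquad\{x\in U,\ r_1\le r\},\quad r\in\mathbb N.$$

Fix $g\in H$ and $u,v\in F$. By \eqref{e:commute} and \eqref{e:limit}, almost everywhere on $\{c(g,x)=v,\ c(g,y)=u\}$ the pair $((r_1,\xi_1),(r_g,\xi_g))$ lies in the closure of the set of pairs $(\kappa(\f),\kappa(u\f v^{-1}))$. If $r_1=\infty$, then $\xi_1\in\partial F$, and \eqref{e:move} and Lemma \ref{l:growth}(1) give $\xi_g=u\xi_1$. Since $\xi_g(z)=\xi_1(gz)$, criterion (b) of Section \ref{s:amenable} shows that $\R$ is amenable on the sets of the first kind.

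Now consider a set of the second kind. Fix a finite symmetric set $S\subset H$ and an integer $L$. Join points $z$ and $sz$ of the set, with $s\in S$, if $c(s,x)$ and $c(s,y)$ lie in $F$ and have length at most $L$. The restriction of $\R$ is the increasing union of the relations generated by these graphs. So by criterion (a) it is enough to show that almost every ball of radius $R$ has at most $(4RL+1)q(R)$ points, where $q$ comes from Lemma \ref{l:growth}(2).

The set of $g\in H$ for which $gz$ lies in the ball about $z$ is determined by $x$, $y$ and finitely many of the conditions $r_g\le r$, which are open and closed. By \eqref{e:limit}, it suffices to bound the cardinality of this set for the random data of Step 1, assuming \eqref{e:cyclic} with $\ell=2RL$.

For each $g$ in the set, $\f_g=u\f_1v^{-1}$, where $u=c(g,y)$ and $v=c(g,x)$ have length at most $RL$, and $v$ determines $g$. By Lemma \ref{l:growth}(2), $\f_g$ takes at most $q(R)$ values. If $u\f_1v^{-1}=u'\f_1v'^{-1}$, then $\f_1(v'^{-1}v)=u'^{-1}u$. So by \eqref{e:cyclic}, the element $v'^{-1}v$ lies in a fixed cyclic subgroup of $F$, which has at most $4RL+1$ elements of length at most $2RL$. This gives the required bound.

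\smallskip
{\it Step 3: Proof of (1).}
Let $H$ act on $Z\times Q\times Q$ by means of $c(g,x)$ and $c(g,y)$. The action is free, and its orbit relation restricts to $\R$ on each slice $Z\times\{(q_1,q_2)\}$, so the orbit relation is amenable. Thus there are measurable maps $f_l$ from $Z\times Q\times Q$ to the probability measures on $H$ with $\|f_l(g\zeta)-gf_l(\zeta)\|_1\to0$ for all $g$ and almost every $\zeta$.

Suppose that there is no spectral gap. Squaring almost invariant unit vectors, we obtain probability densities $\alpha$ on $X_0\times Q$ that are almost invariant in $L^1$. The group $H$ acts on the space of ergodic components $e$ of $H'$ in $X_0$. Let $\alpha_e$ be the restriction of $\alpha$ to the part of $X_0\times Q$ over $e$, and consider $\alpha_e\otimes\alpha_e/\|\alpha_e\|_1$, interpreted as $0$ when $\alpha_e=0$. By conditional independence, these functions define a probability density $\alpha'$ on $Z\times Q\times Q$.

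The map $a\mapsto a\otimes a/\|a\|_1$ is $3$-Lipschitz on non-negative $L^1$ functions. Hence $\|g\alpha'-\alpha'\|_1\le3\|g\alpha-\alpha\|_1$. For large $l$, the integral of $f_l$ against $\alpha'$ is then an almost invariant probability measure on $H$, so $H$ is amenable.

\smallskip
{\it Step 4: Proof of (2).}
Let $U\subset X_0$ be the set in question. It is $H'$-invariant, so $\widehat U=\{z\mid x\in U\}$ coincides with $\{z\mid y\in U\}$. Taking fibre products, we see that $\widehat U\times Q\times Q$ lies in the finite part of the action of $\<s\>$, and also of $\<t\>$.

By Poincar\'e recurrence, the first-return maps of $s$ and $t$ to $\widehat U\times\{(1,1)\}$ are measure-preserving bijections. Their graphs lie in $\R$. As $\<s,t\>$ is free and acts freely on $Z$, these maps generate a free action of $F_2$ on $\widehat U$. Since $\R$ is amenable, $\widehat U$ is null.
\end{proof}

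\section{Recognising free factors}\label{s:recognise}

Our aim in this section is the following theorem.

\begin{theorem}\label{t:rank2}
Let $A<F$ be a free factor of rank $2$. For almost every $\w\in\Sigma$ there is a free factor $B$ of rank $2$ with $A\preceq_\w B$.
\end{theorem}

\noindent{\bf Summary of the proof.}
The group $A$ is one factor of a product of $2n-3$ free groups. This product is too large for $Q$, in the sense of Corollary \ref{c:walk}, once we know that Nielsen automorphisms are not carried into $F$. So the Gap Lemma forces the product of all but one of the factors to fix a non-abelian subgroup, whose hull $B$ has rank $2$. We show that the remaining factor is carried into $B$. It can then contain no Nielsen automorphism, so it must be $A$.

\subsection{The standard product}

Fix a basis $a,b,x_3,\dots,x_n$ of $F$ with $A=\<a,b\>$, and put $k=2n-3$. Define embeddings $\iota_1,\dots,\iota_k:A\to\G$ as follows. The first is the inclusion of $A$ in $F$. The others send $w$ to the automorphisms $x_j\mapsto w^{-1}x_j$ and $x_j\mapsto x_jw$, for $3\le j\le n$, where the remaining basis elements are fixed. The images $A_i=\iota_i(A)$ generate their direct product $D$. We write $D_i$ for the product of the $A_j$ with $j\ne i$.

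Regard $\Aut(A)$ as the subgroup of $\G$ that preserves $A$ and fixes each $x_j$. Then $\alpha\iota_i(w)\alpha^{-1}=\iota_i(\alpha(w))$ for $\alpha\in\Aut(A)$. So $P=D\cdot\Aut(A)$ is a group in which each $A_i$ is normal, and $P/D\cong\Out(A)$.

Let $\tau\in\Aut(A)$ be the Nielsen automorphism $a\mapsto a$, $b\mapsto ba$. It fixes $A'=\<a,bab^{-1}\>\cong F_2$. We define $A_i'$, $D'$ and $D_i'$ as above, using $A'$ in place of $A$. Thus $\tau$ commutes with $D'\cong F_2^k$. Note that for $i\ge2$ the element $\iota_i(a)$ is conjugate to $\tau$ in $\G$.

The first part of the next lemma is an observation of Gaboriau and No\^us \cite{GN}.

\begin{lemma}\label{l:standard}
\begin{enumerate}
\item $\beta_{k+1}(P)>0$.
\item Let $d=\iota_i(b)$. Then $\tau$ commutes with $d\tau d^{-1}$, while for $j\ge2$ the elements $\tau$ and $d^j\tau d^{-j}$ freely generate a free group.
\end{enumerate}
\end{lemma}

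\begin{proof}
A subgroup of finite index in $P$ is an extension of $D$ by $F_m$ with $m\ge2$. It has a finite classifying space of dimension $k+1$ and Euler characteristic $(-1)^{k+1}(m-1)$. Its $\ell^2$-Betti numbers vanish below degree $k$, because those of $D$ do \cite[Theorem 7.2]{Lu}. So for this subgroup $\beta_{k+1}-\beta_k=m-1$, which proves (1).

Eliminating the generator $\iota_i(a)=d^{-1}\tau d\tau^{-1}$ gives the presentation $A_i\rtimes\<\tau\>=\<d,\tau\mid[\tau,d^{-1}\tau d]\>$. The normal closure of $\tau$ is therefore the right-angled Artin group on the generators $\tau_j=d^j\tau d^{-j}$, $j\in\Z$, with relations $[\tau_j,\tau_{j+1}]=1$. This proves (2).
\end{proof}

\subsection{Nielsen automorphisms do not become inner}

\begin{proposition}\label{p:nielsen}
The set of $\w$ with $\tau\preceq_\w F$ is null. Hence the same is true of every conjugate of $\tau$.
\end{proposition}

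\begin{proof}
Let $X_\tau=\{x\in X\mid\tau\preceq_xF\}$. We claim that $\Per_x(D_i')$ is non-abelian almost everywhere on $X_\tau$, for each $i$.

Let $X_0$ be the set where it is abelian. The group $H=A_i\rtimes\<\tau\>$ commutes with $D_i'$, and $X_0$ is invariant under both. Suppose that $E=X_0\cap X_\tau$ is not null, and let $d=\iota_i(b)$. By Poincar\'e recurrence, $E\cap d^j\cdot E$ has positive measure for some $j\ge2$. On this set, $\tau\preceq_xF$ and $d^j\tau d^{-j}\preceq_xF$. In view of Lemma \ref{l:standard}(2), this contradicts part (2) of the Gap Lemma, and the claim is proved.

Suppose now that $X_\tau$ is not null. We work on a subset of positive measure where $B_1=\Per_x(D_1')$ and $B_2=\Per_x(D_2')$ are constant. Put $S=N(B_1)\cap N(B_2)$. By \eqref{e:per},
$$D_i'\preceq_x\G_{B_i}\cap S\quad(i=1,2)\qquad\text{and}\qquad D'\times\<\tau\>\preceq_xS.$$
Since $D_i'\cong F_2^{2n-4}$, Lemma \ref{l:jsj} shows that the hull $C_i$ of $B_i$ has rank $2$. Moreover $S$ preserves $C_1$ and $C_2$, so $\tau\preceq_xF\cap S\le C_1\cap C_2$. Thus $C_1\cap C_2$ is non-trivial.

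We shall find a group $\L$ with $D'\preceq_x\L$ and $\delta(\L)\le2n-4$. As $\beta_{2n-3}(D')=1$, this will contradict Proposition \ref{p:embed}(1).

If $C_1\ne C_2$, then $C_1\cap C_2$ is a free factor of rank $1$. We take $\L=N(C_1\cap C_2)$ and apply Lemma \ref{l:factor}(2).

If $C_1=C_2=C$, we take $\L=(\G_{B_1}\cap S)(\G_{B_2}\cap S)$, which is a product of two normal subgroups of $S$. As $D'=D_1'D_2'$, Lemma \ref{l:calculus}(3) gives $D'\preceq_x\L$. The quotient $\L/\G_C$ is virtually polycyclic by Lemma \ref{l:jsj}(1), so $\delta(\L)\le\delta(\G_C)\le2n-4$.
\end{proof}

\begin{corollary}\label{c:some-i}
For almost every $\w$ there is an index $i$ such that $\Per_\w(D_i\rtimes\<\tau\>)$ is non-abelian.
\end{corollary}

\begin{proof}
Let $X_i\subset X$ be the set where this subgroup is abelian. It is invariant under $D_i\rtimes\<\tau\>$ and under $A_i'$, and these two groups commute. So $X_0=\bigcap X_i$ is invariant under $D'\times\<\tau\>$.

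Suppose that $X_0$ is not null. By part (1) of the Gap Lemma, $A_i'$ has spectral gap on $L^2(X_i\times Q)$, and hence on $L^2(X_0\times Q)$. By Proposition \ref{p:nielsen}, $\tau$ has no non-zero invariant vector there. Corollary \ref{c:walk} gives $\vcd(Q)>k$, whereas $\vcd(Q)=2n-3=k$.
\end{proof}

\subsection{The remaining factor}

Fix $i$ and let $\Sigma_i$ be the set where $\Per_\w(D_i)$ is non-abelian. It is invariant under $P\times\G$. By \eqref{e:per} and Lemma \ref{l:jsj}, the hull $B=B(\w)$ of $\Per_\w(D_i)$ has rank $2$ on $\Sigma_i$. The map $\w\mapsto B(\w)$ is $P$-invariant and $\G$-equivariant. The three lemmas below are statements about almost every $\w\in\Sigma_i$.

The kernel of $N(B)\to\Out(B)\cong{\rm GL}(2,\Z)$ is
$$I(B)=B\times\G_B.$$
Since $\Out(B)$ is virtually free, each two-ended subgroup lies in a unique maximal one. The maximal ones are self-normalising, and any two of them have finite intersection. For a maximal two-ended subgroup $V<\Out(B)$, let $\widehat V<N(B)$ be its preimage. This is the stabiliser in $\G$ of the pair $(B,V)$.

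We record two consequences for a subgroup $H<\G$.

\smallskip
(i) {\em If $H\preceq_\w\widehat V$ for two different $V$, then $H\preceq_\w I(B)$.} This follows from Lemma \ref{l:calculus}(1) and (2).

\smallskip
(ii) {\em If $H\preceq_\w\G_{B'}$ for a non-abelian $B'\le B$, then $H\preceq_\w\widehat V$ for some $V$.} Indeed, by Lemma \ref{l:jsj}(1), the image of $\G_{B'}$ in $\Out(B)$ is finite or two-ended.

\begin{lemma}\label{l:normal}
If $J$ is normal in $P$ and $J\preceq_\w\widehat V$ for some $V$, then $J\preceq_\w I(B)$. Moreover $D_i\preceq_\w\G_B$.
\end{lemma}

\begin{proof}
Consider the set of $\w$ for which there is exactly one such $V$. On this set the pair $(B,V)$ is a $P$-invariant, $\G$-equivariant function of $\w$, so $P\preceq_\w\widehat V$ by Lemma \ref{l:calculus}(4). But Lemmas \ref{l:delta} and \ref{l:factor} give
$$\delta(\widehat V)\le\vcd(B\times\G_B)\le2n-3=k,$$
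while $\beta_{k+1}(P)>0$. So the set is null by Proposition \ref{p:embed}(1), and the first assertion follows from (i).

Let $B'=\Per_\w(D_i)$. By \eqref{e:per} and (ii), the first assertion applies to $J=D_i$. Hence $D_i\preceq_\w I(B)\cap\G_{B'}=\G_B$.
\end{proof}

\begin{lemma}\label{l:inner}
If $H<\G$ commutes with $D_i'$ and $H\preceq_\w I(B)$, then $H\preceq_\w B$.
\end{lemma}

\begin{proof}
Fix a value of $B$, and consider the set of $\w\in\Sigma$ for which $D_i'\preceq_\w\G_B$ and $H\preceq_\w I(B)$ hold but $H\preceq_\w B$ does not. By Lemma \ref{l:normal}, it suffices to prove that this set is null. It is invariant under $D_i'H$ on the left and $I(B)$ on the right, and $D_i'H\preceq_\w I(B)$ on it by Lemma \ref{l:calculus}(3). So if it is not null, it has an invariant subset $\Sigma'$ such that $\Sigma'/I(B)$ has finite positive measure.

Put $\Omega=\Sigma'/B$. The group $\G_B$ acts on $\Omega$ with a fundamental domain of finite measure. By the choice of $\Sigma'$, the group $H$ has no non-zero invariant vector in $L^2(\Omega)$.

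Since $D_i'\preceq_\w\G_B$, the set $\Sigma'$ is covered by countably many $(D_i'\times\G_B)$-invariant subsets $\Sigma''$ such that $\Sigma''/\G_B$ has finite fibres over $X$. As $B\cap\G_B=1$, the maps $\Sigma''\to\Omega$ are finite-to-one. We can therefore partition $\Omega$ into countably many $D_i'$-invariant sets, each of which is the image of a $D_i'$-invariant subset of $\Sigma$ under a map with fibres of constant finite size. Pulling back functions, we see that $L^2(\Omega)$ embeds in a multiple of $L^2(\Sigma)$ as a representation of $D_i'$, and hence in a multiple of the regular representation.

Thus each of the $2n-4$ factors of $D_i'$ has spectral gap on $L^2(\Omega)$. Corollary \ref{c:walk} gives $\vcd(\G_B)>2n-4$, contrary to Lemma \ref{l:factor}(1).
\end{proof}

\begin{lemma}\label{l:last}
If $\Per_\w(D_i\rtimes\<\tau\>)$ is non-abelian, then $A_i\preceq_\w B$.
\end{lemma}

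\begin{proof}
By Lemma \ref{l:inner} and Proposition \ref{p:nielsen}, the relation $\tau\preceq_\w I(B)$ fails almost everywhere on $\Sigma_i$. As $B(\w)$ is $P$-invariant, the same is true for each conjugate $\sigma$ of $\tau$ in $P$. So by (i) there is at most one $V$ with $\sigma\preceq_\w\widehat V$. We denote it by $V_\w(\sigma)$ when it exists. For $g\in P$ we have
\begin{equation}\label{e:V}
V_{g\w}(g\sigma g^{-1})=V_\w(\sigma),
\end{equation}
in the sense that if one side is defined then so is the other and they agree.

If two such conjugates $\sigma$ and $\sigma'$ commute, then \eqref{e:V} shows that $V_\w(\sigma)$ is a $\sigma'$-invariant function of $\w$. Lemma \ref{l:calculus}(4) then gives $V_\w(\sigma')=V_\w(\sigma)$, in the same sense. We apply this to $\tau$ and $d\tau d^{-1}$, where $d=\iota_i(b)$, and obtain
$$V_{d\w}(\tau)=V_{d\w}(d\tau d^{-1})=V_\w(\tau).$$
The function $V_\w(\tau)$ is also invariant under $\iota_i(a)$, which commutes with $\tau$. So it is $A_i$-invariant. Wherever $V=V_\w(\tau)$ is defined we therefore have $A_i\preceq_\w\widehat V$. Lemma \ref{l:normal} improves this to $A_i\preceq_\w I(B)$, and Lemma \ref{l:inner} to $A_i\preceq_\w B$.

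Finally, $B'=\Per_\w(D_i\rtimes\<\tau\>)$ is contained in $\Per_\w(D_i)\le B$, and $\tau\preceq_\w\G_{B'}$. If $B'$ is non-abelian, then $V_\w(\tau)$ is defined, by (ii).
\end{proof}

\noindent{\bf End of the Proof of Theorem \ref{t:rank2}.}
By Corollary \ref{c:some-i}, for almost every $\w$ there is an $i$ such that $\Per_\w(D_i\rtimes\<\tau\>)$ is non-abelian. Then $\w\in\Sigma_i$, and Lemma \ref{l:last} provides a free factor $B$ of rank $2$ with $A_i\preceq_\w B$. If $i\ge2$, then $\iota_i(a)$ is a conjugate of $\tau$ with $\iota_i(a)\preceq_\w F$. By Proposition \ref{p:nielsen}, this happens only on a null set. So $i=1$, and $A_1=A$.
\qed

\section{Incidence: the proofs of Theorems \ref{thm1} and \ref{thm2}}\label{s:end}

\subsection{From the coupling to the free factor complex}

\begin{proposition}\label{p:incidence}
For almost every $\w$, each free factor $C$ of rank $1$ or $2$ satisfies $C\preceq_\w\theta_\w(C)$ for a unique free factor $\theta_\w(C)$ of the same rank. The map $\theta_\w$ is a bijection, and both it and its inverse preserve inclusion.
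\end{proposition}

\begin{proof}
Theorem \ref{t:rank2} applies to the countably many factors of rank $2$, and also to the coupling with its sides exchanged.

Suppose that $A\preceq_\w B$, with both of rank $2$, and choose $A^*$ of rank $2$ with $B\preceq^\w A^*$. By Lemma \ref{l:calculus}(5), $A\cap A^*$ has finite index in $A$, so $A^*=A$. If also $A\preceq_\w B^*$ with $B^*$ of rank $2$, the same argument with the sides exchanged, applied to $B\preceq^\w A\preceq_\w B^*$, gives $B^*=B$. Thus $\preceq_\w$ and $\preceq^\w$ define mutually inverse bijections on the factors of rank $2$.

As $n\ge3$, a factor $C$ of rank $1$ is the intersection of two distinct factors $A$ and $A^*$ of rank $2$. Then $C\preceq_\w\theta_\w(A)\cap\theta_\w(A^*)$. This intersection is non-trivial because $C$ is infinite, so it is a free factor of rank $1$. The argument of the previous paragraph now applies in rank $1$.

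Finally, if $C<A$, then $C\preceq_\w\theta_\w(C)\cap\theta_\w(A)$. So this intersection is non-trivial, and $\theta_\w(C)<\theta_\w(A)$. By symmetry, the inverse of $\theta_\w$ also preserves inclusion.
\end{proof}

\noindent{\bf End of the Proof of Theorem \ref{thm1}.}
By Proposition \ref{p:incidence} and Theorem \ref{t:incidence}, for almost every $\w$ there is a unique $\Theta(\w)\in\G$ such that
$$C\preceq_\w\Theta(\w)^{-1}(C)$$
for all free factors $C$ of rank $1$ or $2$. These are countably many measurable conditions, so $\Theta$ is measurable. By Lemma \ref{l:calculus}(1),
$$g(C)\preceq_{g\w\gamma}\gamma^{-1}\Theta(\w)^{-1}(C)=(g\,\Theta(\w)\gamma)^{-1}(g(C)),$$
so $\Theta(g\w\gamma)=g\,\Theta(\w)\gamma$.

An automorphism that fixes a subgroup of finite index in $F$ is trivial, so every non-trivial conjugacy class of $\G$ is infinite. If $\Theta'$ is a second equivariant map, then $\Theta(\w)\Theta'(\w)^{-1}$ descends to $X$ and its law is invariant under conjugation. It must therefore be trivial almost everywhere.
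\qed

\subsection{Measure equivalence, orbit equivalence and lattices}

The remaining deductions follow Furman \cite{Fu1,Fu2}. We use his reconstruction theorem in the following form; see \cite[Theorem 3.5]{Ki2} and \cite[\S2]{BFS}. Suppose that the non-trivial conjugacy classes of a countable group $G$ are infinite, and that every self-coupling of $G$ has a $(G\times G)$-equivariant measurable map to $G$. Then for every coupling $\Omega$ of $G$ with a countable group $\L$, there are a homomorphism $\rho:\L\to G$ and a measurable map $\Psi:\Omega\to G$ with
$$\Psi(g\w\lambda)=g\,\Psi(\w)\rho(\lambda).$$

\noindent{\bf Proof of Theorem \ref{thm2}.}
Theorem \ref{thm1} allows us to apply this to a coupling $\Omega$ of $\G$ with $\L$. The set $\Omega_1=\Psi^{-1}(1)$ is a fundamental domain for $\G$, so it has finite positive measure. It is invariant under $\ker\rho$, which is therefore finite. The sets $g\Omega_1$, for $g\in\G/\rho(\L)$, have disjoint images of equal positive measure in $\Omega/\L$, so $\rho(\L)$ has finite index.

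Conversely, a countable group is measure equivalent to its subgroups of finite index and to its quotients by finite normal subgroups.
\qed

\begin{corollary}
Let $n\ge3$. Suppose that a free ergodic p.m.p.\ action of $\Aut(F_n)$ is stably orbit equivalent to a free ergodic p.m.p.\ action of a countable group $\L$ on $Y$. Then there is a homomorphism $\rho:\L\to\Aut(F_n)$, with finite kernel and image of finite index, such that the first action is induced from the action of $\rho(\L)$ on $Y/\ker\rho$.
\end{corollary}

\begin{proof}
A stable orbit equivalence gives a coupling $\Omega$ for which the two actions are those on $\Omega/\L$ and $\G\backslash\Omega$, see \cite{Fu2}. In the notation above, $Y\cong\Omega_1$ and $\Omega\cong\G\times\Omega_1$, so $\Omega/\L\cong\G\times_\L Y$.
\end{proof}

\begin{corollary}
Let $n\ge3$. If $\Aut(F_n)$ is a lattice in a locally compact second countable group $G$, then $G=K\rtimes\Aut(F_n)$ for a compact open normal subgroup $K$.
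\end{corollary}

\begin{proof}
With its Haar measure, $G$ is a self-coupling of $\G$, so we obtain $\Theta:G\to\G$. The self-coupling $G\times_\G G$ carries the two equivariant maps $(g,h)\mapsto\Theta(gh)$ and $(g,h)\mapsto\Theta(g)\Theta(h)$, and these agree by uniqueness. So $\Theta$ coincides almost everywhere with a continuous homomorphism \cite[Appendix B]{Zi}. By equivariance, this homomorphism is the identity on $\G$. Its kernel is open and is a fundamental domain for $\G$, so it has finite Haar measure and is compact.
\end{proof}

\begin{remark}
Theorem \ref{thm1} is false for $n=2$. The group $\Aut(F_2)$ has index $5$ in its abstract commensurator, which is the extended mapping class group of the sphere with five punctures \cite{BW}. That larger group is a self-coupling of $\Aut(F_2)$ with no equivariant map to $\Aut(F_2)$. On the other hand, Kida's theorem \cite{Ki1} applies to this mapping class group. Combining it with Theorem \ref{thm2}, we see that for every $n\ge2$, a countable group measure equivalent to $\Aut(F_n)$ is commensurable with $\Aut(F_n)$ up to finite kernel.
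\end{remark}

\begin{thebibliography}{CFW}

\bibitem[Ad]{Ad} S. Adams, Indecomposability of equivalence relations generated by word hyperbolic groups, Topology 33 (1994).

\bibitem[BFS]{BFS} U. Bader, A. Furman and R. Sauer, Integrable measure equivalence and rigidity of hyperbolic lattices, Invent. Math. 194 (2013).

\bibitem[BP]{BP} I. Benjamini and Y. Peres, Markov chains indexed by trees, Ann. Probab. 22 (1994).

\bibitem[BB]{BB} M. Bestvina and M. R. Bridson, Rigidity of the free factor complex, arXiv:2306.05941.

\bibitem[BW]{BW} M. R. Bridson and R. D. Wade, Commensurations of $\Aut(F_N)$ and its Torelli subgroup, Geom. Funct. Anal. 34 (2024); arXiv:2306.13437.

\bibitem[CK]{CK} I. Chifan and Y. Kida, OE and W* superrigidity results for actions by surface braid groups, Proc. London Math. Soc. 111 (2015).

\bibitem[CFW]{CFW} A. Connes, J. Feldman and B. Weiss, An amenable equivalence relation is generated by a single transformation, Ergodic Theory Dynam. Systems 1 (1981).

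\bibitem[CV]{CV} M. Culler and K. Vogtmann, Moduli of graphs and automorphisms of free groups, Invent. Math. 84 (1986).

\bibitem[Fu1]{Fu1} A. Furman, Gromov's measure equivalence and rigidity of higher rank lattices, Ann. of Math. 150 (1999).

\bibitem[Fu2]{Fu2} A. Furman, Orbit equivalence rigidity, Ann. of Math. 150 (1999).

\bibitem[Ga]{Ga} D. Gaboriau, Invariants $\ell^2$ de relations d'\'equivalence et de groupes, Publ. Math. IH\'ES 95 (2002).

\bibitem[GLP]{GLP} D. Gaboriau, G. Levitt and F. Paulin, Pseudogroups of isometries of $\mathbb R$ and Rips' theorem on free actions on $\mathbb R$-trees, Israel J. Math. 87 (1994).

\bibitem[GLy]{GLy} D. Gaboriau and R. Lyons, A measurable-group-theoretic solution to von Neumann's problem, Invent. Math. 177 (2009).

\bibitem[GN]{GN} D. Gaboriau and C. No\^us, On the top-dimensional $\ell^2$-Betti numbers, Ann. Fac. Sci. Toulouse Math. 30 (2021).

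\bibitem[GH]{GH} V. Guirardel and C. Horbez, Measure equivalence rigidity of $\Out(F_N)$, arXiv:2103.03696.

\bibitem[GL1]{GL1} V. Guirardel and G. Levitt, The outer space of a free product, Proc. London Math. Soc. 94 (2007).

\bibitem[GL2]{GL2} V. Guirardel and G. Levitt, Deformation spaces of trees, Groups Geom. Dyn. 1 (2007).

\bibitem[GL3]{GL3} V. Guirardel and G. Levitt, McCool groups of toral relatively hyperbolic groups and stabilizers of automorphisms, Algebr. Geom. Topol. 15 (2015); arXiv:1408.0418.

\bibitem[KM]{KM} A. S. Kechris and B. D. Miller, Topics in Orbit Equivalence, Lecture Notes in Math. 1852, Springer, 2004.

\bibitem[Ki1]{Ki1} Y. Kida, Measure equivalence rigidity of the mapping class group, Ann. of Math. 171 (2010).

\bibitem[Ki2]{Ki2} Y. Kida, Rigidity of amalgamated free products in measure equivalence, J. Topol. 4 (2011).

\bibitem[Le]{Le} G. Levitt, Automorphisms of hyperbolic groups and graphs of groups, Geom. Dedicata 114 (2005).

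\bibitem[Lu]{Lu} W. L\"uck, $L^2$-Invariants: Theory and Applications to Geometry and $K$-Theory, Springer, 2002.

\bibitem[MV]{MV} A. Martino and E. Ventura, Fixed subgroups are compressed in free groups, Comm. Algebra 32 (2004).

\bibitem[Oz]{Oz} N. Ozawa, Solid von Neumann algebras, Acta Math. 192 (2004).

\bibitem[Po]{Po} S. Popa, Strong rigidity of II$_1$ factors arising from malleable actions of $w$-rigid groups, I, Invent. Math. 165 (2006).

\bibitem[Sa]{Sa} R. Sauer, $L^2$-Betti numbers of discrete measured groupoids, Internat. J. Algebra Comput. 15 (2005); arXiv:math/0312411.

\bibitem[Th]{Th} A. Thom, $L^2$-invariants and rank metric, in: $C^*$-algebras and Elliptic Theory II, Birkh\"auser, 2008.

\bibitem[Zi]{Zi} R. J. Zimmer, Ergodic Theory and Semisimple Groups, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
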